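\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ol}{\mathcal{O}_\lambda}

\title{Liouville flows and the Gromov width of coadjoint orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{53D05, 32Q15, 14M15}

\begin{document}

\begin{abstract}
We prove the sharp lower bound for the Gromov width of every coadjoint orbit of a compact connected Lie group, rational or not, by letting a small Darboux ball grow under a gradient flow.
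\end{abstract}

\maketitle

\section{Introduction}

Gromov's non-squeezing theorem \cite{Gr} shows that volume is not the only obstruction to placing a ball symplectically inside a manifold. Write
$$B_a=\{w\in\R^{2N};\ \pi|w|^2<a\}$$
for the open ball of \emph{capacity} $a$, with the standard form $\omega_{st}$. For a symplectic manifold of dimension $2N$, the least upper bound of the capacities of symplectically embedded balls is called its \emph{Gromov width}.

Let $K$ be a compact connected Lie group with Lie algebra $\mathfrak k$, and let $S\subset K$ be a maximal torus with Lie algebra $\mathfrak s$. We regard $\mathfrak s^*$ as the subspace of $S$-fixed points in $\mathfrak k^*$. Every coadjoint orbit is the orbit $\Ol$ of some $\lambda\in\mathfrak s^*$. It carries the Kostant--Kirillov--Souriau form, the $K$-invariant symplectic form with
$$\omega^{KKS}_\lambda(\xi^\#,\eta^\#)=\langle\lambda,[\xi,\eta]\rangle,\qquad \xi,\eta\in\mathfrak k.$$
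Here $\xi^\#$ is the vector field generated by $\xi$. As in \cite{FLP}, the circle is $\R/\Z$, so $\xi\in\mathfrak s$ acts on a vector of weight $\mu$ by the scalar $2\pi i\langle\mu,\xi\rangle$.

A conjecture attributed to Karshon and Tolman expresses the Gromov width of $\Ol$ through the coroots of $K$. Fang, Littelmann and Pabiniak \cite[Theorem 1.1]{FLP} proved the lower bound in this conjecture for $K$ simple and $\lambda$ on a rational line. We give a short proof of their theorem, which needs neither hypothesis.

\begin{theorem}\label{main}
Let $K$ be a compact connected Lie group, and let $\lambda\in\mathfrak s^*$ be such that $\Ol$ is not a point. Then the Gromov width of $(\Ol,\omega^{KKS})$ is at least
\begin{equation}\label{formula}
\min\{\,|\langle\lambda,\alpha^\vee\rangle|;\ \alpha^\vee\text{ a coroot with }\langle\lambda,\alpha^\vee\rangle\neq0\,\}.
\end{equation}
\end{theorem}

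The idea is as follows. The orbit is a complex submanifold of a product of projective spaces. In an affine chart, the gradient flow of the Fubini--Study potential multiplies the symplectic form by $e^t$, and so it turns a small Darboux ball into larger and larger ones. The only question is how long the flow exists. Restriction to a submanifold can only shorten a gradient, so this is settled by a computation in projective space. Apart from textbook Lie theory, the proof uses the local Darboux theorem and Bernoulli's inequality.

Caviedes Castro \cite{CC} showed that \eqref{formula} is an upper bound for the Gromov width of $\Ol$ for all $\lambda$, when $K$ is simple. Hence:

\begin{corollary}\label{cor}
If $K$ is a compact connected simple Lie group and $\lambda\ne0$, then the Gromov width of $(\Ol,\omega^{KKS})$ equals \eqref{formula}.
\end{corollary}

\begin{example}
Let $K=Sp(3)$ and $\lambda=\sqrt2\,(\epsilon_1+\epsilon_2)+\epsilon_3$. This point lies on a wall of the Weyl chamber and on no rational line. In terms of fundamental weights, $\lambda=(\sqrt2-1)\varpi_2+\varpi_3$. We will view $\Ol$ inside $\PP^{13}\times\PP^{13}$, where the lines in the two factors have areas $\sqrt2-1$ and $1$. Its Gromov width is the smaller of the two areas.
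\end{example}

The same flow produces a ball of the limiting size. This was known from \cite[Proposition 1.4]{FLP} for generic rational orbits outside the types $\tt G_2$, $\tt F_4$ and $\tt E_8$.

\begin{proposition}\label{attained}
Under the hypotheses of Theorem~\ref{main}, the open ball of capacity \eqref{formula} embeds symplectically into $(\Ol,\omega^{KKS})$.
\end{proposition}

Section~\ref{history} reviews earlier work and the sources of our tools. Section~\ref{tools} contains two lemmas, one on orbits and one on flows. In Section~\ref{proof} we deduce Theorem~\ref{main} from the existence of a suitable vector field, which is constructed in Section~\ref{field}. Proposition~\ref{attained} is proved in Section~\ref{maximal} and is not needed for the theorem.

\section{Some history, and known constructions of large balls}\label{history}

The lower bound \eqref{formula} was established in stages, among them the following:
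\begin{itemize}
\item complex Grassmannians, by Karshon and Tolman \cite{KT} and by Lu \cite{Lu};
\item a class of generic orbits of $U(n)$, by Zoghi \cite{Z};
\item all orbits of $U(n)$ and $SO(2n)$, and most orbits of $SO(2n+1)$, by Pabiniak \cite{P};
\item generic rational orbits of $Sp(n)$, by Halacheva and Pabiniak \cite{HP};
\item rational orbits of all simple groups, by Fang, Littelmann and Pabiniak \cite{FLP};
\item generic orbits of all simple groups, without rationality, by Alekseev, Hoffman, Lane and Li \cite{AHLL}.
\end{itemize}
For the remaining orbits, Hoffman and Lane \cite{HL} reduced the bound to an algebraic conjecture on orderings of roots.

These proofs obtain balls from Hamiltonian torus actions. In \cite{FLP} the action comes from a degeneration of the orbit \cite{HK,Kav}, and the size of the ball is that of a simplex in a Newton--Okounkov body. The simplex is found by a study of bases of representations.

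For integral $\lambda$ there is a second route. The Gromov width of a polarized manifold is at least the Seshadri constant of the polarization; see \cite{MP}, \cite{BC} and \cite[Theorem 5.1.22]{Laz}. If $a$ denotes the number \eqref{formula}, the line bundle of $\lambda$ is the $a$-th power of a very ample bundle times a globally generated one, so its Seshadri constant is at least $a$. This deduction is brief, but the construction of the ball lies in the quoted theorem. That construction passes through a K\"ahler form on a blow-up, a symplectic blow-down and a Moser isotopy. One can instead glue a model potential into the given one with a regularized maximum, and then return to the original form by a Moser isotopy. This is the method of Witt Nystr\"om \cite{WN}, used recently in another setting in \cite{OA}. Our argument involves no degeneration, blow-up or gluing, and it never deforms the symplectic form of the orbit.

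The tools we use are classical. The projective model of Lemma~\ref{model} is standard, and we prove it to fix the constants. The potential in Section~\ref{field} is Calabi's diastasis \cite{Ca}. That the gradient of a K\"ahler potential is a Liouville field is basic to the work of Eliashberg and Gromov \cite{EG}, and rescaling a subset by a Liouville flow is a familiar device there. Biran \cite{Bi} used such flows on complements of hyperplane sections to study embeddings of balls, and Opshtein \cite{Op} extended this to divisors with real weights. What we add is the observation that the estimate \eqref{estimate} lets the flow run long enough to give the sharp bound.

\section{Projective models and Liouville flows}\label{tools}

Hermitian products $(\cdot,\cdot)$ are antilinear in the first variable. We normalize the Fubini--Study form so that lines have area one: in an affine chart,
$\omega_{FS}=\frac{i}{2\pi}\partial\bar\partial\log(1+|z|^2)$.
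For a unit vector $v$ in a Hermitian space $V$, this form is $\frac1\pi\operatorname{Im}(\cdot,\cdot)$ on $T_{[v]}\PP(V)=v^\perp$.

The orbit, its form and the number \eqref{formula} depend only on the restriction of $\lambda$ to $[\mathfrak k,\mathfrak k]$, and they are unchanged if $\lambda$ is moved by the Weyl group. We may therefore assume that $K$ is simply connected and that $\lambda$ is dominant. Numbering the simple roots $\alpha_j$ and the fundamental weights $\varpi_j$ suitably, we have
$$\lambda=a_1\varpi_1+\cdots+a_r\varpi_r,\qquad a_j=\langle\lambda,\alpha_j^\vee\rangle>0.$$
The $a_j$ are real numbers. Let $V_j$ be the irreducible unitary representation of $K$ with lowest weight $-\varpi_j$, and let $v_j$ be a unit vector of that weight. Put
\begin{equation}\label{ambient}
X=\PP(V_1)\times\cdots\times\PP(V_r),\qquad \Omega=a_1\omega_{FS}\oplus\cdots\oplus a_r\omega_{FS}.
\end{equation}

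\begin{lemma}\label{model}
The $K$-orbit $M$ of $p=([v_1],\ldots,[v_r])$ is a compact complex submanifold of $X$, and $(M,\Omega|_M)$ is symplectomorphic to $(\Ol,\omega^{KKS})$.
\end{lemma}

\begin{proof}
The point $p$ is fixed by a Borel subgroup $B$ of the complexification $G$ of $K$, and $G=KB$. So the compact submanifold $M$ is a $G$-orbit, hence complex, and $\Omega|_M$ is K\"ahler.

Root vectors send $v_j$ into other weight spaces, which are orthogonal to $v_j$. Thus
$$(v_j,\xi v_j)=-2\pi i\langle\varpi_j,\xi\rangle\qquad\text{for all }\xi\in\mathfrak k.$$
In particular the stabilizer $K_p$ lies in $K_\lambda$, and $k\cdot p\mapsto k\cdot\lambda$ is a well-defined equivariant map $M\to\Ol$. Since $(v_j,\xi v_j)$ and $(v_j,\eta v_j)$ are imaginary, the components of $\xi v_j$ and $\eta v_j$ along $v_j$ do not contribute to $\operatorname{Im}(\xi v_j,\eta v_j)$. As $\xi,\eta\in\mathfrak k$ act by skew-Hermitian operators,
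$$\Omega_p(\xi^\#,\eta^\#)=\sum_j\frac{a_j}{\pi}\operatorname{Im}(\xi v_j,\eta v_j)
=-\sum_j\frac{a_j}{2\pi i}(v_j,[\xi,\eta]v_j)=\langle\lambda,[\xi,\eta]\rangle.$$
So the map pulls $\omega^{KKS}$ back to the nondegenerate form $\Omega|_M$. It is therefore an immersion, and $\dim K_p=\dim K_\lambda$. The group $K_\lambda$ is the centralizer of a torus, hence connected. Thus $K_p=K_\lambda$, and the map is a diffeomorphism.
\end{proof}

The second lemma produces the balls.

\begin{lemma}\label{flow}
Let $(U,\omega)$ be a symplectic manifold and let $a>0$. Suppose that a vector field $Z$ on $U$, a smooth function $h\colon U\to[0,a)$ and a symplectic embedding $f\colon B_\varepsilon\to U$ of some small ball satisfy:
\begin{enumerate}
\item[(i)] $Z$ is a Liouville field, that is, $\mathcal L_Z\omega=\omega$;
\item[(ii)] $Zh\le h$, and $\{h\le c\}$ is compact for every $c<a$;
\item[(iii)] $h(f(w))=\pi|w|^2+O(|w|^3)$ as $w\to0$.
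\end{enumerate}
Then $B_b$ embeds symplectically into $U$ for every $b<a$.
\end{lemma}

\begin{proof}
Let $\psi_t$ be the local flow of $Z$. By (i), $\psi_t^*\omega=e^t\omega$. By (ii), $h(\psi_t(x))\le e^th(x)$ for $t\ge0$, as long as the trajectory exists. So if $e^th(x)<a$, the trajectory of $x$ cannot leave the compact set $\{h\le e^th(x)\}$ before time $t$, and $\psi_t(x)$ is defined.

Fix $b<a$. By (iii), as $t\to\infty$,
$$e^t\,h\big(f(e^{-t/2}w)\big)=\pi|w|^2+O(e^{-t/2})$$
uniformly in $w\in B_b$. For large $t$ this is less than $a$, so
\begin{equation}\label{embedding}
F_t(w)=\psi_t\big(f(e^{-t/2}w)\big)
\end{equation}
is defined on all of $B_b$. It is a composition of embeddings, and $F_t^*\omega=e^te^{-t}\omega_{st}=\omega_{st}$.
\end{proof}

\section{Proof of the main theorem}\label{proof}

It remains to supply the data for Lemma~\ref{flow}. No Lie theory is involved in this step, which is carried out in the next section.

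\begin{proposition}\label{data}
Let $(X,\Omega)$ be any product of projective spaces as in \eqref{ambient}, and let $0<a\le\min_j a_j$. Every compact complex submanifold $M\subset X$ of positive dimension has an open subset $U$ which, with $\omega=\Omega|_U$, admits $Z$, $h$ and $f$ as in Lemma~\ref{flow}.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $a$ be the number \eqref{formula}. Each $a_j=\langle\lambda,\alpha_j^\vee\rangle$ occurs in that minimum, so $a\le a_j$. By Lemma~\ref{model}, Proposition~\ref{data} applies to $\Ol$. Lemma~\ref{flow} then embeds $B_b$ symplectically into $\Ol$ for every $b<a$.
\end{proof}

\section{A Liouville field from the Fubini--Study potential}\label{field}

\begin{proof}[Proof of Proposition~\ref{data}]
Choose $p\in M$. After a unitary transformation of each factor, $p$ is the origin of the standard affine chart $A=\C^{n_1}\times\cdots\times\C^{n_r}$ of $X$. On $A$ we have
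$$\Omega=\frac{i}{2\pi}\partial\bar\partial\varphi,\qquad
\varphi(z_1,\ldots,z_r)=\sum_j a_j\log(1+|z_j|^2).$$
Let $J$ be the complex structure and $g=\Omega(\cdot,J\cdot)$ the K\"ahler metric. Set
$$U=M\cap A,\qquad Z=\frac1{4\pi}\nabla^U\varphi,\qquad h=a\big(1-e^{-\varphi/a}\big),$$
where $\nabla^U$ is the gradient for the induced metric on $U$.

(i) Since $U$ is a complex submanifold, we have on $U$
$$\iota_Z\omega=-g(Z,J\cdot)=-\frac1{4\pi}d\varphi\circ J=\frac{i}{4\pi}(\bar\partial\varphi-\partial\varphi).$$
Hence $\mathcal L_Z\omega=d\iota_Z\omega=\frac i{2\pi}\partial\bar\partial\varphi=\omega$.

(ii) The sublevel sets of $\varphi$ in $A$ are compact and $M$ is closed, so $\{x\in U;\ h(x)\le c\}$ is compact for $c<a$. On the $j$-th factor of $A$, the metric and the differential of $\varphi$ are
$$g(u,v)=\frac{a_j}{\pi}\operatorname{Re}\left[\frac{(u,v)}{1+|z_j|^2}-\frac{(u,z_j)(z_j,v)}{(1+|z_j|^2)^2}\right],
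\qquad d\varphi(v)=\frac{2a_j\operatorname{Re}(z_j,v)}{1+|z_j|^2}.$$
Taking $u=z_j$ shows that the ambient gradient $\nabla^A\varphi$ has components $2\pi(1+|z_j|^2)z_j$. Therefore $|\nabla^A\varphi|^2=d\varphi(\nabla^A\varphi)=4\pi\sum_ja_j|z_j|^2$. Now $\nabla^U\varphi$ is the orthogonal projection of $\nabla^A\varphi$ to $TU$, and so
\begin{equation}\label{estimate}
Z\varphi=\frac{|\nabla^U\varphi|^2}{4\pi}\le\frac{|\nabla^A\varphi|^2}{4\pi}=\sum_ja_j|z_j|^2\le a\big(e^{\varphi/a}-1\big).
\end{equation}
The last step is Bernoulli's inequality, which applies because $a_j/a\ge1$:
$$e^{\varphi/a}=\prod_j(1+|z_j|^2)^{a_j/a}\ge1+\sum_j\frac{a_j}{a}|z_j|^2.$$
Multiplying \eqref{estimate} by $e^{-\varphi/a}$ gives $Zh\le h$.

(iii) Let $f\colon B_\varepsilon\to U$ be a Darboux chart with $f(0)=p$. After composing with a linear symplectic map and decreasing $\varepsilon$, we may assume that $df_0$ is an isometry from Euclidean space onto $(T_pU,g_p)$. Near the origin of $A$, both $\varphi$ and $h$ have the form
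$$\sum_ja_j|z_j|^2+O(|z|^4)=\pi g_p(z,z)+O(|z|^4).$$
Substituting $z=f(w)=df_0(w)+O(|w|^2)$ gives $h(f(w))=\pi|w|^2+O(|w|^3)$.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\begin{remark}
For $M=X=\PP^N$ and $a=a_1$, every inequality in \eqref{estimate} is an equality, and the balls exhaust the complement of a hyperplane. For other $M$, the estimate says that trajectories escape to infinity no faster than in this model.
\end{remark}

\section{A ball of maximal capacity}\label{maximal}

To pass from the balls $B_b$ with $b<a$ to $B_a$, we choose $f$ so that \eqref{embedding} does not depend on $t$. We use the following special case of Sternberg's linearization theorem; a short proof is given in \cite[Lemma 2.1]{Me}. \emph{If $Y$ is a smooth vector field near $0\in\R^m$ with $Y(w)=w+O(|w|^2)$, then there is a local diffeomorphism $\chi$ with $\chi(0)=0$, $d\chi_0=\mathrm{id}$ and $(\chi^*Y)(w)=w$.}

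\begin{proof}[Proof of Proposition~\ref{attained}]
Keep the notation of Sections~\ref{proof} and~\ref{field}. In the chart $f$, the potential is $\pi|w|^2+O(|w|^3)$ and the metric is Euclidean at the origin. So $(f^*Z)(w)=w/2+O(|w|^2)$. Apply the linearization theorem to $Y=2f^*Z$, and replace $f$ by the restriction of $f\circ\chi$ to a small ball.

Condition (iii) still holds, $f^*\omega$ still equals $\omega_{st}$ at the origin, and now $(f^*Z)(w)=w/2$. By (i), the coefficients of $f^*\omega$ are invariant under the dilations $w\mapsto sw$, $0<s\le1$. They are therefore constant, and the new $f$ is again symplectic.

The proof of Lemma~\ref{flow} thus applies to this $f$. Moreover, $\psi_s(f(e^{-s/2}w))=f(w)$ for $s\ge0$ and $w$ in the domain of $f$. Hence $F_{t+s}(w)=F_t(w)$ whenever $F_t(w)$ is defined. The embeddings of the balls $B_b$, $b<a$, therefore extend one another, and together they give a symplectic embedding of $B_a$.
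\end{proof}

\end{document}
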